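\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsmath,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Uniqueness and non-uniqueness of homogeneous\\ Navier--Stokes flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Navier--Stokes equation on $\R^2$ with spatially homogeneous random data is studied in a scale of weighted Hilbert spaces. For smooth data with exponential tails, which include Gaussian initial fields and Gaussian white-in-time forcing, we construct a global strong solution and prove that it is the only homogeneous solution of finite mean energy and dissipation. We also show that uniqueness fails for a smooth homogeneous force with finite moments of all orders.
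\end{abstract}

\section{Introduction}

Homogeneous turbulence is modelled by random solutions of the equation
\begin{equation}\label{nse}
du=(\Delta u-u\cdot\nabla u-\nabla p+f)\,dt+dW,\qquad \dv u=0,\qquad u(0)=u_0,
\end{equation}
in the whole space, with a law that is invariant under translations. Such solutions have finite energy per unit volume and infinite total energy. Their existence was proved by Vishik and Fursikov \cite{VF} and by Foias and Temam \cite{FT}; see \cite{Ba} for the stochastic equation. These constructions use compactness and do not show that the data determine the solution. To our knowledge, this question has remained open even in the plane, and even for a smooth Gaussian $u_0$ without forcing.

The deterministic theory on $\R^2$ covers bounded velocities \cite{GMS,Ze}. For the Euler equation it also covers growing velocities with bounded vorticity \cite{CoK,CK}. Existence in weighted energy spaces is treated in \cite{FL}. A typical homogeneous Gaussian field has neither bounded velocity nor bounded vorticity. There are then arbitrarily unstable regions far from the origin, and the pressure transmits their influence with only polynomial decay.

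The purpose of this paper is to answer the uniqueness question in the plane in two directions. The answer is positive for smooth data with exponential tails (Theorem \ref{th-ex}). It is negative if one assumes only that the force has finite moments of all orders (Theorem \ref{th-non}). The dividing line is the growth of $\nabla u$. The bound $\log|x|\log\log|x|$ implies uniqueness, whereas $\log|x|(\log\log|x|)^\theta$ does not, for any $\theta>1$.

The positive result uses the idea of Daletskii \cite{Dal}, who extended Ovsyannikov's method to stochastic systems on graphs with unbounded degrees. A coefficient that grows slowly at infinity is unbounded in each weighted space, but acts between two such spaces with a controlled singularity. Here the coefficient is $\nabla u$, the weights are exponential in $\log|x|$, and the singularity is $\delta^{-1}\log(1/\delta)$, where $\delta$ is the loss of the index. We close the estimate by interpolation, as in Yudovich's argument \cite{Yu}. The required bound on $\nabla u$ comes from It\^o's formula for the vorticity and a local energy estimate of the type used in \cite{Ze,CK}.

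In the counterexample, a perturbation arrives from infinity through a hierarchy of unstable eddies. We use Vishik's unstable vortex \cite{Vi}, in the compactly supported form of \cite{ABC}, and Golovkin's reduction of forced non-uniqueness to a linear problem \cite{Go}. In the examples of \cite{Vi,ABC,CP} the solutions separate at an initial singularity. Ours are smooth up to $t=0$.

\section{Setting}

We fix $T>0$. The disc with centre $x$ and radius $r$ is denoted by $D(x,r)$, and $D_r:=D(0,r)$. We write $\Av_L$ for the average over $D_L$. Sums over $L,L'$ run over $1,2,4,\dots$. Set
\[
\Lambda(L):=\log(e+L)\,\log\log(e^e+L).
\]
Let $\phi$ be a smooth cut-off equal to $1$ on $D_1$ and supported in $D_2$, and let $\phi_L:=\phi(\cdot/L)$.

Let $\Gamma=-(2\pi)^{-1}\log|x|$. The pressure $p[S]$ of a matrix field $S$ is defined on $D_{2L}$ as $p_L'+p_L''$, where
\[
p_L'=\partial_i\partial_j\Gamma*(1_{D_{4L}}S_{ij}),\qquad
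p_L''(x)=\int_{|y|>4L}\big(\partial_i\partial_j\Gamma(x-y)-\partial_i\partial_j\Gamma(y)\big)S_{ij}(y)\,dy .
\]
Changing $L$ changes this function by a constant. For $1<r<\infty$,
\begin{equation}\label{press}
\|p_L'\|_{L^r}\lesssim\|S\|_{L^r(D_{4L})},\qquad
\sup_{D_{2L}}|p_L''|\lesssim L\sum_{L'\ge L}\frac{\Av_{L'}|S|}{L'} .
\end{equation}
We set $P\dv S:=\dv S+\nabla p[S]$. This is the usual choice of pressure for non-decaying flows. It excludes the spurious solutions $u=c(t)$, $p=-c'(t)\cdot x$.

We collect the data in the field $z(t)=u_0+\int_0^tf\,ds+W(t)$ and understand (\ref{nse}) as the distributional identity
\begin{equation}\label{int}
u(t)=z(t)+\int_0^t\big(\Delta u-P\dv(u\otimes u)\big)\,ds,\qquad t\le T.
\end{equation}

\begin{definition}
A divergence-free solution of (\ref{int}) with $\nabla u\in L^2([0,T];L^2_{\rm loc})$ is \emph{tempered} if there are $C>0$ and $g\in L^1(0,T)$ such that, for all $L\geq1$,
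\[
\sup_t\Av_L|u(t)|^2\le CL^{1/4},\qquad(\Av_L|\nabla u(t)|^2)^{1/2}\le g(t)\Lambda(L).
\]
\end{definition}

\begin{remark}\label{rem-temp}
A homogeneous solution with finite mean energy and dissipation, that is,
\begin{equation}\label{fin}
\E\sup_t\int_{D_1}|u|^2+\E\int_0^T\!\!\int_{D_1}|\nabla u|^2<\infty,
\end{equation}
is almost surely tempered. Indeed, both $\sum_LL^{-1/4}\sup_t\Av_L|u|^2$ and $\int_0^T\sum_L\Lambda(L)^{-2}\Av_L|\nabla u|^2dt$ have finite expectation.
\end{remark}

We work in the scale of Hilbert spaces $X_\beta$, $\beta>0$, with the norms
\[
\|w\|_\beta^2:=\sum_LL^{-\beta}\Av_L|w|^2\asymp\int(1+|x|)^{-2-\beta}|w|^2dx .
\]
For $0<\delta\le1/4$ we have
\begin{equation}\label{sing}
\Lambda(L)\lesssim\delta^{-1}\log(1/\delta)\,L^\delta,\qquad
\|w\|_{1-\delta}\le\|w\|_1^{1-2\delta}\|w\|_{1/2}^{2\delta}.
\end{equation}

\begin{condition}\label{cond}
On a filtered probability space, the fields $u_0,f,W$ are divergence-free, smooth in $x$ and jointly homogeneous. The pair $(u_0,f)$ is $\mathcal F_0$-measurable, $f\in C([0,T];C^\infty)$, and $W$ is an $(\mathcal F_t)$-Wiener process with values in $C^\infty$. For some $c>0$,
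\[
\E\exp\Big(c\|u_0\|_{C^2(D_1)}+c\sup_t\|f(t)\|_{C^2(D_1)}\Big)<\infty .
\]
\end{condition}

\begin{example}
By Fernique's theorem, the moment assumption holds for all smooth homogeneous Gaussian fields. It also holds for a superposition of copies of a smooth compactly supported eddy, centred at the points of a Poisson process. No smallness or mixing is required.
\end{example}

\section{Main results}

Our first result is deterministic.

\begin{theorem}[Uniqueness]\label{th-un}
Let $u,u'$ be tempered solutions with the same $z$. Assume that, for some $b\in L^1(0,T)$ and all $L\geq1$,
\begin{equation}\label{strain}
\|\nabla u(t)\|_{L^\infty(D_L)}\le b(t)\Lambda(L).
\end{equation}
Then $u'=u$.
\end{theorem}

\noindent\textbf{Proof.} Let $w=u'-u$ and $y(t)=\|w(t)\|_1^2$. The norm $\|w(t)\|_{1/2}$ is bounded because both solutions are tempered. We apply Theorem \ref{th-scale} below and (\ref{sing}), choosing $\delta=1/\log(1/y(s))$ if $0<y(s)\le e^{-4}$ and $\delta=1/4$ otherwise. This gives
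\[
y(t)\lesssim\int_0^th(s)\,\varpi(y(s))\,ds,\qquad h\in L^1,
\]
where $\varpi(y)=y\log(1/y)\log\log(1/y)$ for $y\le e^{-4}$, and $\varpi$ is constant for larger $y$. Since $\int_0dy/\varpi(y)=\infty$, Osgood's lemma implies $y=0$. \hfill$\square$

\medskip
The next two theorems are proved in Section \ref{sec-rand}.

\begin{theorem}[Well-posedness]\label{th-ex}
Under Condition \ref{cond}, equation (\ref{nse}) has an adapted homogeneous solution $u$ on $[0,T]$ that satisfies (\ref{strain}) almost surely and
\[
\E\sup_t\|u(t)\|_{C^1(D_1)}^q<\infty\quad\text{for all }q<\infty .
\]
This solution is a measurable, translation-equivariant function of $z$. Every tempered solution with the same data coincides with it almost surely. In particular, the law of the data determines the law of a homogeneous solution satisfying (\ref{fin}), and the solution is spatially ergodic if the data are.
\end{theorem}

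\begin{theorem}[Non-uniqueness]\label{th-non}
Let $\theta>1$, $u_0=0$ and $W=0$. There exist jointly homogeneous divergence-free fields $f,u_+,u_-$, almost surely smooth on $[0,T]\times\R^2$, with the following properties.

(i) Both $u_+$ and $u_-$ solve (\ref{nse}), and $\E|u_+(t,0)|^2\ne\E|u_-(t,0)|^2$ for some $t$.

(ii) For every $k$, the $C^k([0,T]\times D_1)$-norms of $f$ and $u_\pm$ have finite moments of all orders.

(iii) Almost surely, $\sup_t\|\nabla u_\pm(t)\|_{L^\infty(D_L)}=O\big(\log L\,(\log\log L)^\theta\big)$ as $L\to\infty$.
\end{theorem}

\begin{remark}
By (iii), the power of $\log\log L$ in (\ref{strain}) cannot be increased. We do not claim that the tail assumption on the data in Condition \ref{cond} is optimal. Our counterexample needs a force, and the unforced problem for arbitrary data of finite mean energy is not decided here.
\end{remark}

\section{Proof of the estimate in the scale}

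\begin{theorem}\label{th-scale}
Under the assumptions of Theorem \ref{th-un}, there is $h\in L^1(0,T)$ such that $w=u'-u$ satisfies
\[
\|w(t)\|_1^2\le\int_0^th(s)\inf_{0<\delta\le1/4}\Big(\delta^{-1}\log(1/\delta)\,\|w(s)\|^2_{1-\delta}\Big)ds .
\]
\end{theorem}

\noindent\textbf{Proof.} Put $a_L=\Av_L|w|^2$, $S=w\otimes w+u\otimes w+w\otimes u$ and $q=p[S]$. By Ladyzhenskaya's inequality and (\ref{press}), $S$ and $q$ are locally square integrable in space-time. Hence $\partial_tw\in L^2_tH^{-1}_{\rm loc}$, $w(0)=0$, and the local energy identity gives
\[
\frac12\frac d{dt}\int\phi_L^2|w|^2\le\int\phi_L^2|\nabla u||w|^2+\frac12\int|w|^2\big(\Delta\phi_L^2+u'\cdot\nabla\phi_L^2\big)+\int q\,w\cdot\nabla\phi_L^2 .
\]
Let $h=1+b+g+g'$, where $g,g'$ are the functions in the definition of temperedness for $u,u'$. By (\ref{strain}), $\|u\|_{L^\infty(D_{4L})}\lesssim Lh\Lambda(L)$. With all norms taken over $D_{4L}$, Ladyzhenskaya's inequality gives
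\[
L^{-3}\|w\|_{L^3}^3\lesssim L^{-3}\|w\|_{L^2}^2\big(\|\nabla w\|_{L^2}+L^{-1}\|w\|_{L^2}\big)\lesssim h\Lambda(L)a_{4L}.
\]
We divide the energy inequality by $L^2$. We use (\ref{press}) with $r=3/2$ for $w\otimes w$, and with $r=2$ for the rest of $S$. All terms except the contribution of $q_L''$ are then $O(h\Lambda(L)a_{4L})$.

For the remaining term, note that $a_{L'}\le L'\|w\|_1^2$ and $\Av_{L'}|S|\lesssim (L')^{1/8}a_{L'}^{1/2}$. Its contribution is therefore at most a constant times
\[
a_{2L}^{1/2}\sum_{L'\ge L}(L')^{-7/8}a_{L'}^{1/2}\lesssim L^{1/8}\|w\|_1^2 .
\]
We integrate in time, multiply by $L^{-1}$ and sum over $L$ to obtain
\[
\|w(t)\|_1^2\lesssim\int_0^th(s)\sum_LL^{-1}\Lambda(L)a_L(s)\,ds .
\]
The first inequality in (\ref{sing}) completes the proof. \hfill$\square$

\section{Homogeneous random flows}\label{sec-rand}

\subsection{Existence of the dynamics}

If $z$ is continuous in time with values in $C_c^\infty$, the classical two-dimensional theory applied to $u-z$ gives a unique solution, which is continuous in every $H^s$. We need a local bound for it that does not depend on the size of the support. Write $\omega=\curl u$ and $Z(x)=\sup_t\|z(t)\|_{C^2(D(x,1))}$.

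\begin{lemma}\label{lem-loc}
For such a solution, set
\[
A=2+\Big(\int(1+|x|)^{-3}\Big(Z(x)^{16}+\int_0^T|\omega(t,x)|^{16}dt\Big)dx\Big)^{1/16}.
\]
Then $\sup_t\|u(t)\|_{C^{5/4}(D_1)}\le CA^\kappa$, where $\kappa$ is an absolute constant and $C$ depends only on $T$.
\end{lemma}

The proof is postponed to Section \ref{sec-aux}.

\medskip
\noindent\textbf{Proof of Theorem \ref{th-ex}.}

\textbf{Step 1. Truncation.} Let $\psi_y$ be the stream function of $z$ that vanishes at $y$. Set $z^{k,y}=\nabla^\perp(\phi_{2k}(\cdot-y)\psi_y)$, and let $u^{k,y}$ be the corresponding solution. Take $\xi$ uniformly distributed in $D_1$ and independent of the data, and put $z^k=z^{k,k\xi}$, $u^k=u^{k,k\xi}$. Then $z^k=z$ on $D_k$.

By Condition \ref{cond} and Fernique's theorem, $\|Z(x)\|_{L^q(\Omega)}\lesssim q$. Moreover,
\[
|\psi_y(x)|\le|x-y|\int_0^1|z(y+s(x-y))|\,ds .
\]
Minkowski's inequality shows that the same moment bound holds for $z^{k,y}$, uniformly in $k,x,y$. The truncation is linear, and this argument applies separately to $u_0$, $f$ and $W$.

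\textbf{Step 2. Moments of the vorticity.} For even $q$ let $m(t)^q=k^{-2}\,\E\int|\omega^{k,0}(t)|^q$. We apply It\^o's formula, with the usual localization, to the vorticity equation. The transport term vanishes and the viscous term is non-positive. The truncated data are supported in $D_{4k}$, so Step 1 and H\"older's inequality give
\[
m(t)^q\le(Cq)^q+Cq^2\int_0^t(m^{q-1}+m^{q-2})\,ds\le(Cq)^q+C'q\int_0^t(m^q+q^q)\,ds .
\]
Thus $m\lesssim q$. By homogeneity, $\omega^{k,y}(t,x)$ has the same law as $\omega^{k,0}(t,x-y)$. Averaging over $y\in D_k$, we obtain
\begin{equation}\label{vort}
\|\omega^k(t,x)\|_{L^q(\Omega)}\lesssim q\qquad\text{for all }k,t,x\text{ and }q\ge2 .
\end{equation}

\textbf{Step 3. The bound on the gradient.} Let $K_k(x)=2+\sup_t\|u^k(t)\|_{C^{5/4}(D(x,1))}$. Lemma \ref{lem-loc} centred at $x$, together with (\ref{vort}) and Minkowski's inequality, gives
\begin{equation}\label{Kq}
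\|K_k(x)\|_{L^q(\Omega)}\lesssim q^\kappa .
\end{equation}
Define
\[
K_k^*=\sup_{n\ge2}n^{-\kappa-2}\sup_{|x|\le e^n}K_k(x),\qquad
b_k(t)=\sup_{n\ge2}n^{-1}\|\omega^k(t)\|_{L^n(D_{e^n})}.
\]
Covering $D_{e^n}$ by unit discs and using (\ref{Kq}) with $q=n$, we get $\E K_k^*\lesssim1$. By (\ref{vort}), $\PP(b_k(t)>\lambda)\le\sum_{n\ge2}\pi e^{2n}(C/\lambda)^n$. Hence
\begin{equation}\label{Nk}
\sup_k\E\mathcal N_k<\infty,\qquad\text{where }\ \mathcal N_k:=K_k^*+\int_0^Tb_k\,dt .
\end{equation}

Let $n=\lceil\log2L\rceil$ and $K=K_k^*n^{\kappa+2}$. If $L$ is large in terms of $K_k^*$, then $K\le L$ and $K^{8/n}\le2$. Let $\eta_r$ be a radial mollifier supported in $D_r$, and put $r=K^{-4}$. On $D_L$ we have
\[
|\nabla u^k-\eta_r*\nabla u^k|+|\eta_K*\nabla u^k|\lesssim1 .
\]
Also $(\eta_r-\eta_K)*\nabla u^k=J*\omega^k$, where $J=\nabla\nabla^\perp\Delta^{-1}(\eta_r-\eta_K)$. By Newton's theorem $J$ is supported in $D_K$, and $|J(x)|\lesssim(|x|+r)^{-2}$. Thus $\|J\|_{L^{n/(n-1)}}\lesssim K^{8/n}\log K$, and H\"older's inequality gives
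\begin{equation}\label{strk}
\|\nabla u^k(t)\|_{L^\infty(D_L)}\le C(K_k^*)(1+b_k(t))\Lambda(L).
\end{equation}
After enlarging the non-decreasing function $C(\cdot)$, this holds for all $L\ge1$.

\textbf{Step 4. The limit.} Fix a sample and a subsequence along which $\mathcal N_k$ is bounded. Such a subsequence exists almost surely, by (\ref{Nk}) and Fatou's lemma. Along it, $u^k$ is bounded in $L^\infty_tC^{5/4}_{\rm loc}$ and grows at most like a power of $\log|x|$. By (\ref{press}), $\partial_t(u^k-z^k)$ is bounded in $L^\infty_tH^{-1}_{\rm loc}$. The subsequence is therefore precompact in $C([0,T];C^1_{\rm loc})$.

Every limit point is a tempered solution; the far part of the pressure converges by dominated convergence. It satisfies (\ref{strain}), by Fatou's lemma applied to the time integral of $\sup_L\|\nabla u^k(t)\|_{L^\infty(D_L)}/\Lambda(L)$ and by (\ref{strk}). By Theorem \ref{th-un}, all these limit points equal one field $u$, which does not depend on $\xi$, and $u$ is the only tempered solution.

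Since $\PP(\mathcal N_k>M)\lesssim1/M$, it follows that $u^k$ is Cauchy in probability and converges to $u$. Hence $u$ is an adapted measurable function of $z$. The moment bounds follow from (\ref{Kq}). Uniqueness implies equivariance under translations, and so homogeneity and the statement on ergodicity. Uniqueness in the class (\ref{fin}) follows from Remark \ref{rem-temp}. \hfill$\square$

\subsection{The non-uniqueness}

Suppose that the divergence-free fields $v,w$ satisfy
\begin{equation}\label{lin}
\partial_tw-\Delta w+P\dv(v\otimes w+w\otimes v)=0 .
\end{equation}
Then $u_\pm=v\pm w$ both solve (\ref{nse}) with $W=0$ and
\begin{equation}\label{force}
f=\partial_tv-\Delta v+P\dv(v\otimes v+w\otimes w).
\end{equation}
So we look for $v$ such that (\ref{lin}) has a non-zero solution with $w(0)=0$.

We identify $\R^2$ with $\mathbb C$ and set $\sigma(S)=S_{11}-S_{22}+2iS_{12}$ for symmetric matrices $S$. Let $\mathcal K(t,x)$ be the kernel of $-e^{t\Delta}P\dv$. It satisfies the standard Oseen bound $|\mathcal K(t,x)|\lesssim(|x|+\sqrt t)^{-3}$. Differentiating $\Gamma$ three times, and noting that $e^{t\Delta}\Gamma-\Gamma$ has Gaussian decay, we find
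\begin{equation}\label{far}
\mathcal K(t,x)S=\pi^{-1}\,\overline{\sigma(S)x^{-3}}+O(|S||x|^{-4}),\qquad t\le1,\ |x|\ge1 .
\end{equation}
The field generated by a stress $S$ is denoted by $\mathcal KS(t):=\int_0^t\mathcal K(t-s)*S(s)\,ds$.

Let $V$ be a divergence-free field supported in $[0,\tau]\times D_\rho$, and let $h$ be a bounded input. The linear equations
\begin{equation}\label{resp}
g=\mathcal KS,\qquad S=V\otimes(g+h)+(g+h)\otimes V
\end{equation}
have a unique bounded solution. We write $S=S[h]$ and $M[h]=\sigma\big(\iint S[h]\,dx\,dt\big)$. The following two lemmas are proved in Section \ref{sec-aux}.

\begin{lemma}[Amplifier]\label{lem-amp}
There are $\rho,\mu,\kappa,C_0>0$ with the following property. For every large $G$ there are $\tau$ with $e^{\mu\tau}\le C_0G$ and a divergence-free $V\in C_c^\infty((0,\tau)\times D_\rho)$ such that
\[
G\le|M[e_1]|\le C_0G,\qquad
\|S[h](t)\|_{L^\infty}\le C_0\tau^\kappa e^{\mu t}\sup_{s\le\tau}e^{-\mu s}\|h(s)\|_{L^\infty(D_\rho)} .
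\]
Here $e_1=(1,0)$. Each derivative of $V$ is bounded uniformly in $G$.
\end{lemma}

A set is called an \emph{$R$-net} if it consists of exactly one point from each square of the grid $R\mathbb Z^2$, chosen in the closed concentric square of side $R/2$.

\begin{lemma}\label{lem-pole}
There are $c,N>0$ with the following property. Let $\mathcal A$ be a $1$-net, let $1\le|M_a|\le3C_0$, and let $F(\zeta)=\sum_{a\in\mathcal A}M_a(\zeta-a)^{-3}$. Then $\max|F|\ge cr^N$ on every closed disc of radius $r\le1$ that does not meet $\mathcal A$.
\end{lemma}

\noindent\textbf{Proof of Theorem \ref{th-non}.}

\textbf{Step 1. Parameters.} Put $\delta=1/(20(N+3))$. Choose powers $R_j$ of $2$ such that $R_j^{1+\delta}\le R_{j+1}\le2R_j^{1+\delta}$. Set
\[
m_j=R_j^{-10/\delta},\qquad\ell_j^{-2}=\log R_j\,(\log\log R_j)^\theta,\qquad
t_j=\frac{15}\mu\sum_{i\ge j}(\log\log R_i)^{-\theta}.
\]
The sequence $\log\log R_j$ grows linearly and $\theta>1$, so the series converges. We take $R_1$ so large that $t_1\le\min(1,T/2)$, $\rho\ell_1\le1$, and the absorptions below are valid. The interval $I_j=[t_{j+1},t_j]$ has length $(15/\mu)\ell_j^2\log R_j$. We also have
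\[
R_j^{10}\le m_j/m_{j+1}\lesssim R_j^{10}.
\]
The symbol $\mathcal P_j$ stands for a constant times a fixed power of $\log R_j$.

\textbf{Step 2. Periodic solutions.} Fix $n$. We construct an $R_n$-periodic solution $(v,w)$ of (\ref{lin}) on $[0,t_1]$. On $[0,t_{n+1}]$ we let $v=0$ and $w=w(0):=m_{n+1}R_n^{-3}e_1$. For $j=n,n-1,\dots,1$, we place amplifiers at the points of an $R_j$-net $\mathcal A_j$ during the time interval $I_j$, making all choices periodically.

The induction hypothesis is that the stress $v\otimes w+w\otimes v$ on $I_j$ is a sum of terms $S_a$, $a\in\mathcal A_j$, supported in $D(a,1)$, and that
\begin{equation}\label{ind}
m_j\le|M_a|\le3C_0m_j,\qquad\|S_a\|_{L^\infty}\le m_jR_j^{1/10},\qquad M_a:=\sigma\Big(\iint S_a\Big).
\end{equation}
Let $w_j=\sum_{a\in\mathcal A_j}\mathcal KS_a$, so that $w=w(0)+\sum_jw_j$. By (\ref{ind}), $\|w_j\|_{L^\infty}\lesssim m_jR_j^{1/10}$. If $t_j\le t\le1$ and $\operatorname{dist}(x,\mathcal A_j)\ge d$ with $2\le d\le R_j$, then (\ref{far}) gives
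\begin{equation}\label{H}
w_j(t,x)=H_j(x)+O(m_jR_j^{1/10}d^{-4}),\qquad
H_j(x):=\pi^{-1}\overline{\sum_{a\in\mathcal A_j}M_a(x-a)^{-3}} .
\end{equation}

Assume that the levels above $j<n$ have been constructed, and put $\eta=m_{j+1}R_j^{-3}$. The concentric square of each $R_j$-cell contains two discs of radius $R_j/20$ whose centres are $2R_j/5$ apart. At least one of them is at distance at least $R_j/20$ from $\mathcal A_{j+1}$. By Lemma \ref{lem-pole}, rescaled by $R_{j+1}$, and by the choice of $\delta$, this disc contains a point $a$ at which $h_a:=H_{j+1}(a)$ satisfies
\begin{equation}\label{seed}
\eta R_j^{-1/10}\le|h_a|\lesssim\eta .
\end{equation}
These points form $\mathcal A_j$. On $I_j\times D(a,1)$, formula (\ref{H}) for $w_{j+1}$ and the uniform bounds for the higher levels give
\begin{equation}\label{seed2}
\Big|w(0)+\sum_{i>j}w_i-h_a\Big|\lesssim m_{j+1}R_{j+1}^{1/10}R_j^{-4}+m_{j+2}R_{j+2}^{1/10}\lesssim\eta R_j^{-4/5}.
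\end{equation}
For $j=n$ we take the centres of the cells and $h_a=w(0)$. Then (\ref{seed}) and (\ref{seed2}) hold trivially.

At $a$ we use the field $V_a$ of Lemma \ref{lem-amp} with $G_a=2m_j/(\ell_j^3|h_a|)$, rotated so that $e_1$ points along $h_a$. Since $R_j^{10}\le G_a\le R_j^{14}$, its duration satisfies $\tau_a\le(15/\mu)\log R_j$. On $I_j$ we define
\[
v(t,x)=\sum_{a\in\mathcal A_j}\ell_j^{-1}V_a\big(s,(x-a)/\ell_j\big),\qquad s=(t-t_{j+1})/\ell_j^2 .
\]
Then $S_a$ is the rescaled stress (\ref{resp}) for the input
\[
\tilde h_a=w(0)+\sum_{i>j}w_i+\sum_{a'\in\mathcal A_j\setminus\{a\}}\mathcal KS_{a'} .
\]
The rescaling multiplies $S$ by $\ell_j^{-1}$ and $M$ by $\ell_j^3$.

Let $X$ be the supremum of $e^{-\mu s}|\tilde h_a|$ over $a\in\mathcal A_j$ and $I_j\times D(a,1)$. It is finite because $w$ is bounded. By Lemma \ref{lem-amp} and the Oseen bound, the last sum in $\tilde h_a$ is at most $\mathcal P_jR_j^{-3}e^{\mu s}X$ on $D(a,1)$. Absorbing this term gives $X\lesssim\eta$. With (\ref{seed2}) we obtain
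\[
e^{-\mu s}|\tilde h_a-h_a|\lesssim\eta R_j^{-4/5}\le|h_a|R_j^{-7/10}.
\]
The constant input $h_a$ contributes to $M_a$ a number of modulus between $2m_j$ and $2C_0m_j$. By Lemma \ref{lem-amp}, the remainder contributes at most $\mathcal P_jm_jR_j^{-7/10}$. The same lemma gives $\|S_a\|_{L^\infty}\le\mathcal P_jm_j$. This proves (\ref{ind}) at level $j$.

\textbf{Step 3. The homogeneous limit.} On $I_j$, uniformly in $n\ge j$, we have $|\nabla v|\lesssim\ell_j^{-2}$, and each derivative of $v$ is bounded by $\mathcal P_j$. Also $|w|\lesssim m_jR_j^{1/10}$ on $[0,t_j]$. Parabolic regularity for (\ref{lin}) shows that each derivative of $w$ is $O(R_j^{-1})$ on $I_j$.

At distance $R_1^{1/2}$ from a point of $\mathcal A_1$, the nearest pole dominates all other terms in (\ref{H}) and all higher levels. Hence
\begin{equation}\label{nonzero}
\max|w(t_1)|\ge cm_1R_1^{-3/2}\quad\text{on every closed disc of radius }2R_1 .
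\end{equation}

We now translate $(v,w)$ by a vector uniformly distributed in the period cell. The resulting laws are homogeneous, and they are tight on $C^\infty((0,t_1]\times\R^2)$ with the topology of local convergence. Let $(v,w)$ now have the law of a limit point as $n\to\infty$. Equation (\ref{lin}), the derivative bounds and (\ref{nonzero}) pass to the limit. So does the estimate
\[
\PP\big(v\not\equiv0\text{ on }I_j\times D_{R_j^{1/2}}\big)\lesssim R_j^{-1},
\]
because this event is open. In particular, $\E|w(t_1,0)|^2>0$.

For $t\ge t_1$ we put $v(t)=\chi(t-t_1)w(t_1)$, where $\chi\in C_c^\infty(0,\varepsilon)$, $0\le\chi\le1$ and $\chi(\varepsilon/2)=1$. We continue $w$ by (\ref{lin}). On $[t_1,t_1+\varepsilon]$ we have $|w(t)-w(t_1)|\lesssim\sqrt\varepsilon$. For small $\varepsilon$ it follows that, at time $t_1+\varepsilon/2$,
\[
\E|u_+|^2-\E|u_-|^2=4\,\E\,v\cdot w>0 .
\]

\textbf{Step 4. Regularity and tails.} Define $f$ by (\ref{force}). Let $j^*$ be the largest $j$ for which the event displayed in Step 3 occurs, or $1$ if there is none. Then $\PP(j^*\ge j)\lesssim R_j^{-1}$.

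For $j>j^*$, the field $v$ vanishes on $I_j\times D_{R_j^{1/2}}$. On the concentric disc of half this radius, each derivative of $P\dv(v\otimes v)$ is at most $\mathcal P_jR_j^{-1/2}$. Thus all derivatives of $u_\pm$ and $f$ tend to zero, locally uniformly, as $t\to0$. These fields therefore extend smoothly by zero to $t=0$, and (i) follows.

Their $C^k([0,T]\times D_1)$-norms are at most $\mathcal P_{j^*}$, which proves (ii). Finally, $|\nabla u_\pm|\lesssim\ell_{j^*}^{-2}$ on $[0,T]\times D_1$. For large $\lambda$ this gives
\[
\PP\Big(\sup_{[0,T]\times D_1}|\nabla u_\pm|>\lambda\Big)\lesssim\exp\big(-c\lambda(\log\lambda)^{-\theta}\big).
\]
Homogeneity and the Borel--Cantelli lemma imply (iii). \hfill$\square$

\section{Proofs of auxiliary results}\label{sec-aux}

\subsection{Proof of Lemma \ref{lem-loc}}

\textbf{Step 1. Local energy.} Let $v=u-z$ and $a(t)=\big(\int(1+|x|)^{-3}|\omega(t)|^{16}dx\big)^{1/16}$, so that $\|a\|_{L^{16}(0,T)}\le A$. For $x\in D_{8L}$,
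\[
Z(x)\lesssim AL^{1/5},\qquad\|\omega(t)\|_{L^{16}(D(x,1))}\lesssim a(t)L^{1/5}.
\]
For $R\ge1$, to be chosen later, set
\[
Y(t)=A+\sup_{L\ge R}L^{-2/5}(\Av_L|v(t)|^2)^{1/2}.
\]
This function is continuous, $Y(0)=A$, and $\Av_L|u|^2\lesssim Y^2L^{4/5}$ for $L\ge R$.

For a radial mollifier $\eta_r$, the field $u-\eta_r*u$ is the convolution of $\omega$ with a kernel bounded by $C|x|^{-1}1_{D_r}$. Taking $r=L^{1/2}$, we obtain
\begin{equation}\label{sup}
\|u\|_{L^\infty(D_{4L})}\lesssim r^{-1}YL^{7/5}+raL^{1/5}\lesssim L^{9/10}(Y+a),\qquad L\ge R .
\end{equation}
We write the equation as $\partial_tv+\omega u^\perp+\nabla(p+|u|^2/2)=\nabla^\perp\omega$. Since $v^\perp\cdot v=0$,
\[
\frac12\frac d{dt}\int\phi_L^2|v|^2=-\int\phi_L^2\,\omega\,z^\perp\cdot v-\int\omega\curl(\phi_L^2v)+\int\Big(p+\frac{|u|^2}2\Big)v\cdot\nabla\phi_L^2 .
\]
Divide by $L^{14/5}$. After discarding $-\int\phi_L^2\omega^2$, the first two terms are $O(aAY)$. By (\ref{press}) with $r=2$ and by (\ref{sup}), the last term is $O(L^{-1/10}(Y+a)Y^2)$.

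Integrating in time and taking the supremum over $L\ge R$, we find that $\bar Y(t)=\max_{s\le t}Y(s)$ satisfies
\[
\bar Y\le C_1A^2+C_1R^{-1/10}\bar Y^2 ,
\]
where $C_1\ge1$ does not depend on $R$. Choose $R^{1/10}=5C_1^2A^2$. By continuity, $\bar Y\le2C_1A^2$ on $[0,T]$.

\textbf{Step 2. Regularity.} By Step 1 and (\ref{sup}), the norms of $u$ in $L^\infty_tL^2(D_4)$ and of $u\omega$ in $L^8((0,T)\times D_4)$ are bounded by a power of $A$. The function $\zeta=\curl v$ solves
\[
\partial_t\zeta-\Delta\zeta=\dv(\nabla\curl z-u\omega),\qquad\zeta(0)=0 .
\]
The interior H\"older estimate for the heat equation \cite[Ch.~III]{LSU} bounds $\sup_t\|\zeta\|_{C^{1/4}(D_3)}$ by the $L^8((0,T)\times D_4)$-norms of $\zeta$ and $\nabla\curl z-u\omega$. The interior Schauder estimate for $\dv u=0$, $\curl u=\omega$ then gives the result. \hfill$\square$

\subsection{Proof of Lemma \ref{lem-amp}}

We use the following form of Vishik's theorem \cite{Vi}, \cite[Section 2]{ABC}. There are an integer $m\ge2$ and a field $\bar V=\zeta(|x|)x^\perp\in C_c^\infty$, with vorticity $\bar\omega$, such that the operator
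\[
\omega\mapsto-\bar V\cdot\nabla\omega-u_\omega\cdot\nabla\bar\omega
\]
on the $m$-fold rotationally symmetric functions in $L^2(\R^2)$ has an eigenvalue $\lambda_0$ with $\operatorname{Re}\lambda_0>0$. Here $u_\omega$ is the $m$-fold symmetric velocity with vorticity $\omega$.

\textbf{Step 1. Viscous instability.} This perturbation argument follows the pattern of \cite{ABC}. The operator $Q\omega=-u_\omega\cdot\nabla\bar\omega$ is compact. The operators $B_\nu=\nu\Delta-\bar V\cdot\nabla$ generate contraction semigroups, and they converge to $B_0$ on a core as $\nu\to0$. Their resolvents thus converge strongly. Consequently
\[
1-(\lambda-B_\nu)^{-1}Q\ \longrightarrow\ 1-(\lambda-B_0)^{-1}Q
\]
in norm, locally uniformly in $\operatorname{Re}\lambda>0$. By the analytic Fredholm theorem, $\lambda_0$ is an isolated point at which the limit is not invertible. The maximum principle, applied to the inverses on a small disc around $\lambda_0$, shows that $B_\nu+Q$ has an eigenvalue $\lambda$ with $\operatorname{Re}\lambda>0$ for small $\nu>0$.

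The eigenfunction satisfies $(\lambda-\nu\Delta)\omega=-\dv(\bar V\omega+u_\omega\bar\omega)$, so $u_\omega\in L^2$. With $V_0=\bar V/\nu$, the operator
\[
\mathcal Lg=\Delta g-P\dv(V_0\otimes g+g\otimes V_0)
\]
on the divergence-free fields in $L^2$ therefore has an unstable eigenvalue.

This operator is a relatively compact perturbation of $\Delta$. It generates an analytic semigroup, and its spectrum in $\operatorname{Re}\lambda>0$ consists of isolated eigenvalues of finite multiplicity. Let $\mu>0$ be their largest real part. Let $\Pi$ be the spectral projection onto the finite-dimensional real subspace $E$ that corresponds to $\operatorname{Re}\lambda=\mu$. For some $0<\mu'<\mu$ and $k\geq 0$,
\begin{equation}\label{semi}
\|e^{t\mathcal L}\|\lesssim(1+t)^ke^{\mu t},\qquad\|e^{t\mathcal L}(1-\Pi)\|\lesssim e^{\mu't}.
\end{equation}

The field $V$ will consist of a fixed beginning on $[0,2]$, the steady flow $V_0$ on $[2,t_*]$, and one of finitely many endings on $[t_*,t_*+2]$. We set $\tau=t_*+2$. By the energy estimate, solutions of (\ref{resp}) on a fixed time interval depend continuously on $V\in L^2_tL^\infty_x$, for uniformly bounded $V$ with a fixed spatial support. Hence jumps of $V$ in time can be smoothed without destroying strict inequalities.

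\textbf{Step 2. The beginning.} Let $h=e_1$. While $V=V_0$ we have $\partial_tg=\mathcal Lg-\partial_1V_0$. Thus $\Pi g-g_0$ evolves by $e^{t\mathcal L}$, where $g_0=(\mathcal L|_E)^{-1}\Pi\partial_1V_0$.

First take $V=\varepsilon V'$ on $[0,1]$ and $V=V_0$ afterwards, with $V'\in C_c^\infty$ divergence-free. Then
\[
g(1)=-\varepsilon\int_0^1e^{s\Delta}\partial_1V'\,ds+O(\varepsilon^2).
\]
The Fourier multiplier acting on $V'$ is bounded and non-zero almost everywhere, so these integrals are dense among the divergence-free fields in $L^2$. We can therefore choose $V'$ and $\varepsilon$ with $\Pi g(1)\ne g_0$. After smoothing the jumps, we still have $\varphi:=\Pi g(2)-g_0\ne0$. By (\ref{semi}) and the Jordan form of $\mathcal L|_E$, for $t\ge2$ and some $k'\ge0$,
\begin{equation}\label{grow}
g(t)=e^{(t-2)\mathcal L}\varphi+O_{L^2}(e^{\mu't}),\qquad
n(t):=\|e^{(t-2)\mathcal L}\varphi\|_{L^2}\asymp t^{k'}e^{\mu t}.
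\end{equation}

\textbf{Step 3. The ending.} Let $U$ be a compactly supported divergence-free field on $[0,2]$, and let $\psi\in E$. Solve (\ref{lin}) with $v=U$ and $w(0)=\psi$, and put $M_U(\psi)=\sigma\big(\iint(U\otimes w+w\otimes U)\big)$. Clearly $M_0=0$. For $U=\varepsilon V''1_{[0,1]}(t)$,
\[
\operatorname{Re}M_U(\psi)=2\varepsilon\int(V_1''\tilde\psi_1-V_2''\tilde\psi_2)\,dx+O(\varepsilon^2),\qquad
\tilde\psi=\int_0^1e^{s\Delta}\psi\,ds .
\]
Suppose that the integral vanishes for all divergence-free $V''\in C_c^\infty$. Then $\partial_1\tilde\psi_2+\partial_2\tilde\psi_1=0$. Together with $\dv\tilde\psi=0$, this confines the Fourier transform of $\tilde\psi\in L^2$ to two lines, and so $\psi=0$.

Thus for each $\psi\ne0$ there are $U,U'$ with $M_U(\psi)\ne M_{U'}(\psi)$. We may smooth both fields so that they equal $V_0$ near $t=0$ and vanish near $t=2$. Since the unit sphere of $E$ is compact, there is a finite list of such endings with
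\[
\max_{U,U'}|M_U(\psi)-M_{U'}(\psi)|\ge c\|\psi\|_{L^2},\qquad\psi\in E .
\]
Apply this to $\psi=e^{(t_*-2)\mathcal L}\varphi$. The part of $M[e_1]$ accumulated before $t_*$ is the same for all endings. By (\ref{grow}), for large $t_*$ one of the endings gives
\[
cn(t_*)/3\le|M[e_1]|\lesssim n(t_*).
\]
Let $t_*$ be the first integer with $cn(t_*)/3\ge G$. Then $G\le|M[e_1]|\lesssim G$ and $e^{\mu\tau}\lesssim G$. All the fields used are supported in one disc $D_\rho$ and have uniformly bounded derivatives.

\textbf{Step 4. General inputs.} Let $\|h(s)\|_{L^\infty(D_\rho)}\le e^{\mu s}$. By (\ref{semi}) and the energy estimate on the beginning and the ending, the homogeneous evolution from time $s$ to time $t$ has $L^2$-norm $O(\tau^ke^{\mu(t-s)})$. The input acting during $[i,i+1]$ produces a field of norm $O(e^{\mu i})$ on that interval. Summing over $i$ gives $\|g(t)\|_{L^2}\lesssim\tau^{k+1}e^{\mu t}$.

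Extend $g$ by zero to negative times. The Oseen bound gives, for $0<r\le1$,
\[
\|g(t)\|_{L^\infty}\lesssim r^{-1/2}\|g(t-r)\|_{L^2}+r^{1/2}\Big(e^{\mu t}+\sup_{t-r\le s\le t}\|g(s)\|_{L^\infty}\Big).
\]
We multiply by $e^{-\mu t}$, take the supremum over $t$, and fix $r$ small. This yields $\|g(t)\|_{L^\infty}\lesssim\tau^{k+1}e^{\mu t}$, and hence the bound on $S[h]$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem-pole}}

Let $\zeta_0$ be the centre of the disc. After an integer translation, we may assume that it lies in the unit square. There is $\varepsilon_0>0$ such that, if $\operatorname{dist}(\zeta_0,\mathcal A)\le\varepsilon_0$, the nearest pole dominates and $|F(\zeta_0)|\ge1$.

The triples $(\mathcal A,(M_a),\zeta_0)$ with $\operatorname{dist}(\zeta_0,\mathcal A)\ge\varepsilon_0$ form a compact set in the product topology. Each derivative $F^{(k)}(\zeta_0)$ is continuous on this set. These derivatives never vanish simultaneously, because $F$ is meromorphic and has poles. By compactness, there are $N$ and $c>0$ such that $\max_{k\le N}|F^{(k)}(\zeta_0)|\ge c$. Cauchy's inequalities complete the proof. \hfill$\square$

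\end{document}
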